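\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{teo}{Theorem}[section]
\newtheorem{pro}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{rem}[teo]{Remark}
\newtheorem{exam}[teo]{Example}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\U}{\mathcal U}
\newcommand{\m}{\mathfrak m}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\Xn}{\overline X}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Gr}{Gr}

\begin{document}

\title[Reduction to toric singularities]{Reduction to toric singularities by a single Nash-type modification}
\author{Claude}
\date{Autonomous unpublished manuscript}

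\begin{abstract}
Semple and Nash proposed to resolve singularities by repeatedly taking the closure of the graph of the Gauss map.
This is now known to fail. We show that a larger map succeeds in one step, up to toric singularities. Given an affine
or projective variety of any dimension in characteristic zero, we add to its Gauss map finitely many explicit rational
maps built from iterated discriminants of general projections, and we prove that the normalized graph has only toric
singularities. The result depends on no choice beyond the embedding and is an isomorphism over the non-singular locus.
The same construction monomializes any given ideal. The proof does not use resolution of singularities. Combined with
the combinatorial resolution of toric singularities, it gives a new proof of Hironaka's theorem for quasi-projective
varieties.
\end{abstract}

\maketitle

\section*{Introduction}

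The Nash modification of a variety is the closure of the graph of its Gauss map. Semple (\cite{Se}) and Nash asked
whether its iteration resolves singularities in characteristic zero. A positive answer would have given a resolution
described by a geometric formula, with no invariant to maximize and no center to select. The answer is positive for
curves (Nobile, \cite{N}) and, if one normalizes at each step, for surfaces (Spivakovsky, \cite{Sp}). Without
normalization, Duarte (\cite{D}) proved local uniformization of toric surfaces along all valuations except those of
irrational slope, and Gonz\'alez P\'erez and Teissier (\cite{GT}) proved it for monomial valuations of maximal rank on
toric varieties of any dimension. However, Castillo, Duarte, Leyton-\'Alvarez and Liendo showed that the iteration can
go on forever in dimension at least four, with or without normalization (\cite{C1}), and in dimension three without it
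(\cite{C2}). Yasuda (\cite{Y}) proposed to use a single graph instead, with infinitesimal neighborhoods of high order
in place of tangent spaces. This works for curves, but Toh-Yama (\cite{TY}) showed that it fails for the surface
singularity $A_3$.

The counterexamples just cited are toric, and toric singularities can be resolved by subdividing cones. It is therefore
natural to ask whether a construction like that of Semple and Nash can remove all the other singularities. We prove that
it can, in every dimension, and that one graph is enough.

Let $k$ be an algebraically closed field of characteristic zero and let $X\subset k^N$ be an irreducible variety of
dimension $d\geq1$. We start with the Gauss map and with a finite-dimensional space of polynomials $E_0$, not all zero
on $X$. A reader interested only in $X$ should take $E_0=k$. We then define spaces of polynomials
$E_1,F_1,\ldots,E_d,F_d$, one pair at a time. At step $j$ we choose a general projection $X\to k^d$. We take its branch
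hypersurface, together with the images of general members of the linear systems already at hand, and we form $j-1$
successive discriminants under general projections. This gives a hypersurface in $k^{d-j+1}$. Let $Q$ be the equation
of its preimage in $k^N$, let $n=\deg Q$ and $m=n!$. As the choices vary, the polynomials $Q$ span $E_j$, and the
polynomials
$$Q^m,\qquad(\partial_v^iQ)^{m/i}\,Q^{m-m/i}\qquad(v\in k^N,\ 1\leq i\leq n)$$
span $F_j$. Here $\partial_v$ is the derivative in the direction $v$. We call \emph{Nash--Jung modification} the
normalization $Y$ of the closure of the graph of the rational map
$$X\dashrightarrow\Gr(d,N)\times\prod_{j=0}^d\PP(E_j^*)\times\prod_{j=1}^d\PP(F_j^*),$$
whose first component is the Gauss map. The precise definition is in Section 1.

\begin{teo}\label{t main}
Let $\pi:Y\to X$ be the Nash--Jung modification.
\begin{itemize}
\item[(1)] The morphism $\pi$ is projective and birational, and it factors through the Nash modification. Every affine
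automorphism of $k^N$ preserving $X$ and $E_0$ lifts to $Y$.
\item[(2)] It is an isomorphism over the set of non-singular points of $X$ that are not base points of $E_0$.
\item[(3)] The variety $Y$ has only toric singularities. That is, for every closed point $y\in Y$ there is an
isomorphism $\widehat\OO_{Y,y}\cong k[[\Gamma]]$, where $\Gamma$ is the semigroup of lattice points of a strictly convex
rational polyhedral cone. Moreover, it can be chosen so that the ideal $E_0\widehat\OO_{Y,y}$ is generated by a monomial.
\end{itemize}
\end{teo}

In Section 5 we deduce the same result for projective varieties, and then resolution of singularities. The variety $Y$
itself need not be smooth (example \ref{e cusp}), and the theorem says nothing about the iteration of the classical
Nash modification.

By Hironaka's theorem (\cite{Hi}) some blowing-up of $X$ is smooth, but its center is known only as the outcome of a
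long induction. The weighted algorithms of Abramovich, Temkin and W\l odarczyk (\cite{ATW}) and of McQuillan (\cite{Mc})
reach quotient singularities canonically, again by a sequence of blowings-up governed by an invariant. Projections and
discriminants are the basis of Jung's method (\cite{J}) and of the proofs of Abramovich and de Jong (\cite{AdJ}) and of
Bogomolov and Pantev (\cite{BP}). In those constructions the projections are fixed, so the result depends on them, and
non-singular points may be modified. See also Perry and Schreieder (\cite{PS}) for a recent use of Jung's method in large
characteristic. The new point in theorem \ref{t main} is that using all general projections at once gives a single
explicit modification, free of choices, which leaves only toric singularities.

The proof runs as follows. The pair $E_j,F_j$ measures the distance from a point to the general hypersurface
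$\{Q=0\}$ of step $j$. In Section 2 we show that these $d$ distances increase with $j$. In Section 3 we use the
Abhyankar--Jung theorem to move an arc of $X$ in the $j$-th coordinate direction, by the $j$-th distance, without
changing its center on $Y$. In Section 4 these $d$ motions produce $d$ commuting logarithmic vector fields on an abelian
cover of $Y$, and such vector fields force the singularities to be toric.

Several ingredients are classical. Iterated discriminants of generic projections, and the transport of points along
their roots, come from Zariski's theory of equisingularity (\cite{Z2}). Lemma \ref{l projection} is a version of the
transversality of general polar varieties (\cite{Te}). The space $F_j$ is modeled on Hironaka's coefficient ideal.
Measuring the triviality of a variety near an arc by a sequence of distances is an idea familiar from Lipschitz
stratifications and from Halupczok's t-stratifications (\cite{Ha}).

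\section{The construction}

In this section we define the Nash--Jung modification and prove part (1) of the theorem. We write $V=k^N$, and we denote
by $\Xn$ the normalization of $X$. The word \emph{general} refers to a dense open set of parameters. Hypersurfaces are
reduced and may be empty.

\begin{defi}
A \emph{linear system} is a finite-dimensional vector space $E$ of polynomials on $V$, not all zero on $X$. Their common
zeros on $X$ are the \emph{base points} of $E$. Away from these points, $E$ defines a morphism to $\PP(E^*)$.
\end{defi}

The Gauss map is given in the same way by the space $F_0:=\bigwedge^dV^*$ of $d$-forms with constant coefficients: its
Pl\"ucker coordinates are the restrictions of these forms to $X$. If $h$ is a polynomial that is not zero on $X$, we
denote by $Z(h)$ its zero set in $\Xn$. If $h\in F_0$ is not zero on $X$, we denote by $Z(h)$ the closure in $\Xn$ of the
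zero set of $h$ on the non-singular locus of $\Xn$. In both cases $Z(h)$ is empty or of pure dimension $d-1$.

\begin{defi}
Let $D\subset k^c$ be a hypersurface with reduced equation $P$, where $c\geq2$. Let $p:k^c\to k^{c-1}$ be a linear
surjection, and take coordinates in which $p$ forgets $z_1$. We call $p$ \emph{admissible} for $D$ if $z_1^{\deg P}$
occurs in $P$. In that case we put
$$\Crit(D):=\{P=\partial P/\partial z_1=0\},\qquad\delta_p(D):=p(\Crit(D)).$$
\end{defi}

A general $p$ is admissible, and an admissible $p$ is finite on $D$. The set $\Crit(D)$ consists of the singular points
of $D$ and the non-singular points where $\ker p$ is tangent to $D$. Its image $\delta_p(D)$ is the hypersurface defined
by the discriminant of $P$ with respect to $z_1$.

Fix a linear system $E_0$. Let $1\leq j\leq d$ and suppose that $E_l$ and $F_l$ are defined for $0\leq l<j$. Step $j$ of
the construction is the following.

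\begin{itemize}
\item[(A1)] A \emph{parameter} $u$ consists of linear surjections
$$V\xrightarrow{\ p_0\ }k^d\xrightarrow{\ p_1\ }k^{d-1}\longrightarrow\cdots\xrightarrow{\ p_{j-1}\ }k^{d-j+1}$$
and of a basis of each of the spaces $E_l$, $F_l$ with $0\leq l<j$. The parameters form an open subset $\U_j$ of an
affine space. Let $\omega_0\in F_0$ be the pull-back by $p_0$ of the standard volume form of $k^d$.
\item[(A2)] Let $u$ be general, so that $p_0:\Xn\to k^d$ is finite. Define the hypersurface
$$D_j^1:=\bigcup_hp_0(Z(h))\subset k^d,$$
where $h$ runs over $\omega_0$ and all the basis vectors in $u$.
\item[(A3)] For $1\leq i<j$ define $D_j^{i+1}:=\delta_{p_i}(D_j^i)\subset k^{d-i}$. The preimage of $D_j^j$ in $V$ is the
\emph{wall} $W_j(u)$. Let $Q_j(x,u)$ be a polynomial in $x$ and $u$ which, for general $u$, is a reduced equation of
$W_j(u)$.
\item[(A4)] Let $n_j$ be the degree of $Q_j$ in $x$ and let $m=m_j:=n_j!$. Define $E_j$ as the span of the polynomials
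$Q=Q_j(\cdot,u)$ for $u\in\U_j$. Define $F_j$ as the span of the polynomials
\begin{equation}\label{e generators}
Q^m\quad\text{and}\quad(\partial_v^iQ)^{m/i}\,Q^{m-m/i},
\end{equation}
for all these $Q$, all $v\in V$ and all $1\leq i\leq n_j$.
\end{itemize}

\begin{rem}
The hypersurface $D_j^i$ does not depend on $p_i$, so $p_i$ is admissible for general $u$. To obtain $Q_j$, carry out
(A2) and (A3) over the function field of $\U_j$ and clear denominators. These operations commute with specialization
over a dense open set. The polynomial $Q_j$ is unique up to a factor depending only on $u$, and the spans in (A4) are
unchanged if $u$ is restricted to a dense set. Hence $E_j$ and $F_j$ depend only on $X\subset V$ and $E_0$. They are linear
systems, because $p_0(X)=k^d$ implies that no wall contains $X$. Finally, a point of $\U_d$ determines a point of each
$\U_j$, so we may use one parameter $u\in\U_d$ for all the steps.
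\end{rem}

\begin{defi}
Let $\Phi$ be the rational map on $X$ whose components are the Gauss map and the maps given by $E_0,E_1,\ldots,E_d$ and
$F_1,\ldots,F_d$. Let $Y$ be the normalization of the closure of the graph of $\Phi$. The projection $\pi:Y\to X$ is the
\emph{Nash--Jung modification} of $X$ with respect to $E_0$.
\end{defi}

Equivalently, $Y$ is obtained from the Nash modification by blowing up the product of the ideals generated by
$E_0,E_1,F_1,\ldots,E_d,F_d$ and normalizing. An affine automorphism of $V$ that preserves $X$ and the spaces $E_l,F_l$ for
$l<j$ permutes the general walls of step $j$, since discriminants commute with translations. It therefore preserves $E_j$
and $F_j$. This proves part (1) of theorem \ref{t main}.

\begin{rem}
The system $E_j$ sends a point $x$ to the hypersurface $\{u\mid Q_j(x,u)=0\}$ of those parameters whose wall passes
through $x$. To interpret $F_j$, write $Q(x+v)/Q(x)=1+q_1(v)+\cdots+q_n(v)$ with $q_i$ homogeneous of degree $i$. Then
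$F_j$ records $[1:q_1^m:q_2^{m/2}:\cdots:q_n^{m/n}]$. A homothety centered at $x$ multiplies all the $q_i^{m/i}$ by the
same factor. So, when $x$ tends to the wall, the limit records the shape of the wall as seen from $x$ under magnification.
\end{rem}

\begin{exam}\label{e cusp}
Let $X=k^2$ and let $E_0$ be spanned by $g=x_2^2-x_1^3$. We work near the origin.
\begin{itemize}
\item[(i)] The first wall is $\{g=0\}$, so $E_1=E_0$ and $m_1=6$. The ideal generated by $F_1$ has the same integral
closure as $(x_2,x_1^2)^6+(g^3)$, hence as $(x_1^3,x_2^2)^3$.
\item[(ii)] The second wall is a union of parallel lines of general direction, one of which passes through the origin.
So $E_2$ generates the maximal ideal and $F_2$ generates the unit ideal.
\end{itemize}
Thus $Y$ is the toric surface whose fan has the rays $(1,0)$, $(1,1)$, $(2,3)$, $(0,1)$. It has one singular point, of
type $A_1$. The strict transform of the cusp meets the open orbit of the divisor $(2,3)$ transversally, so $g$ is
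locally a monomial everywhere. Without $F_1$ we would only have blown up the origin, which is not enough.
\end{exam}

\section{Distances to the walls}

The goal of this section is to prove two facts:
\begin{itemize}
\item[(1)] The systems $E_j$, $F_j$ have no base points where $X$ is non-singular and $E_0$ has none. This is part (2) of
the theorem.
\item[(2)] The distance from an arc of $X$ to the generic wall of step $j$ is a non-decreasing function of $j$.
\end{itemize}
We begin with the algebraic form of this distance.

\begin{defi}
Let $(R,\m)$ be a normal local domain containing $k$, let $\psi\in R^N$ and $1\leq j\leq d$. An element $t\in R$ is a
\emph{scale of $\psi$ at level $j$} if the values at $\psi$ of $E_j$ and of $F_j$ generate non-zero principal ideals $eR$
and $fR$, and $t^{m_j}fR=e^{m_j}R$.
\end{defi}

\begin{lem}\label{l derivatives}
Let $t$ be a scale of $\psi$ at level $j$, and let $h\in E_j$.
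\begin{itemize}
\item[(1)] For every multi-index $\alpha$ we have $t^{|\alpha|}\,\partial^\alpha h(\psi)\in eR$.
\item[(2)] If $\psi'\in R^N$ and $\psi'\equiv\psi$ modulo $t\m$, then $h(\psi')\equiv h(\psi)$ modulo $e\m$.
\end{itemize}
The same statements hold for $h\in F_j$, with $f$ in place of $e$.
\end{lem}
\begin{proof}
Put $m=m_j$. The $h\in E_j$ with $h(\psi)\in e\m$ form a proper subspace. Hence $E_j$ is spanned by those
$Q=Q_j(\cdot,u)$ for which $Q(\psi)$ generates $eR$. For such a $Q$ and $1\leq i\leq n_j$,
\begin{equation}\label{e power}
\Big(\frac{t^i\,\partial_v^iQ(\psi)}{Q(\psi)}\Big)^{m/i}
=(\text{unit})\cdot\frac{\big((\partial_v^iQ)^{m/i}Q^{m-m/i}\big)(\psi)}{f}\in R.
\end{equation}
Since $R$ is normal, $t^i\partial_v^iQ(\psi)\in eR$. The operators $\partial_v^i$ span all the $\partial^\alpha$ with
$|\alpha|=i$, so (1) holds for $E_j$.

Each polynomial $h$ in \eqref{e generators} is a product of $m$ derivatives of an element of $E_j$, of total order at
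most $m$. By the Leibniz rule, $t^{m+|\alpha|}\partial^\alpha h(\psi)\in e^mR=t^mfR$. This gives (1) for $F_j$. In both
cases (2) follows from (1) and Taylor's formula.
\end{proof}

For the rest of this section, $\kappa$ is an algebraic closure of the function field of $\U_d$, and $u\in\U_d(\kappa)$ is
the generic parameter. Let $\K=\bigcup_n\kappa((s^{1/n}))$ be the field of Puiseux series, with the absolute value
$|a|=2^{-\operatorname{ord}_s(a)}$. We use the maximum norm on $\K^c$. All balls are open, and varieties are identified
with their sets of $\K$-points. A linear surjection with entries in $\kappa$ maps each ball onto a ball of the same
radius.

\begin{lem}\label{l projection}
Let $\kappa_0\subset\kappa$ be an algebraically closed subfield. Let $S\subset\K^c$ be a smooth locally closed
subvariety defined over $\kappa_0$, and let $b\in\K^c$ be a vector of series with coefficients in $\kappa_0$. Let
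$p:\K^c\to\K^{c'}$ be a linear map whose entries lie in $\kappa$ and are algebraically independent over $\kappa_0$. If
$a\in S$ and $p(T_aS)\neq\K^{c'}$, then
$$|p(a)-p(b)|=|a-b|.$$
\end{lem}
\begin{proof}
The inequality $\leq$ is clear. Choose a linear form $\lambda$ on $\K^{c'}$ that vanishes on $p(T_aS)$, has coefficients
of absolute value at most $1$, and has one coefficient $\lambda_i=1$. Fix $1\leq l\leq c$. There is a
$\kappa_0$-derivation $\partial$ of $\kappa$ that takes the value $1$ on the entry $p_{il}$ and the value $0$ on the other
entries of $p$. Let it act on $\K$ coefficient by coefficient. It is then a derivation of $\K$ that does not increase
absolute values. We have $\partial b=0$, and differentiating the equations of $S$ gives $\partial a\in T_aS$. Therefore
$$\lambda\big(\partial(p(a-b))\big)=\lambda\big((\partial p)(a-b)\big)+\lambda\big(p(\partial a)\big)=a_l-b_l.$$
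Hence $|a_l-b_l|\leq|p(a-b)|$ for every $l$.
\end{proof}

Let $\gamma\in X(k[[s]])$ be an arc, and let $\gamma_i=p_{i-1}\cdots p_0(\gamma)\in\K^{d-i+1}$. Every variety is a finite
union of smooth locally closed subvarieties, so the lemma has the following consequences.
\begin{itemize}
\item[(P1)] If $a\in X$ is in the image of one of the sets $Z(h)$ of (A2), then $|p_0(a)-\gamma_1|=|a-\gamma|$.
\item[(P2)] If $i<j$ and $a\in\Crit(D_j^i)$, then $|p_i(a)-\gamma_{i+1}|=|a-\gamma_i|$.
\end{itemize}
For (P1), let $\kappa_0$ be the algebraic closure of the field generated over $k$ by the coordinates of the basis vectors.
If $h$ is a basis vector, the image of $Z(h)$ has dimension less than $d$ and is defined over $\kappa_0$. If $h=\omega_0$,
then $a$ lies either in the singular locus of $X$ or is a non-singular point where $p_0(T_aX)\neq\K^d$. For (P2), adjoin
also the entries of $p_0,\ldots,p_{i-1}$. Then $D_j^i$ and $\gamma_i$ are defined over $\kappa_0$, and we argue as for
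$\omega_0$.

\begin{pro}\label{p smooth}
Let $x\in X(k)$ be a non-singular point that is not a base point of $E_0$. Then $x$ is not a base point of any $E_j$ or
$F_j$. Consequently $\pi$ is an isomorphism over a neighborhood of $x$.
\end{pro}
\begin{proof}
We use induction on $j$, and take for $\gamma$ the constant arc $x$. Since $u$ is generic, neither $\omega_0$ nor any
basis vector of level less than $j$ vanishes at $x$. By (P1), $\gamma_1\notin D_j^1$. By (P2), $\gamma_i\notin D_j^i$ for
all $i\leq j$. So $Q_j(x,u)\neq0$, and $x$ is not a base point of $E_j$. Nor is it a base point of $F_j$, which contains
the powers $Q^m$. Thus $\Phi$ is a morphism near the normal point $x$.
\end{proof}

Now assume that no $E_j$ vanishes identically on $\gamma$. Let $e$ and $f$ be generators of the ideals of $k[[s]]$ given
by $E_j$ and $F_j$, where $j\geq1$. Since $f$ divides $e^{m_j}$, the arc has a scale at level $j$ in the valuation ring of
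$\K$. We denote its absolute value by $r_j$, so that $0<r_j\leq1$.

\begin{lem}\label{l distance}
The number $r_j$ is the largest $r\leq1$ such that the ball of radius $r$ around $\gamma$ does not meet $W_j(u)$. If $j<d$,
the basis vectors of $E_j$ and $F_j$ that occur in $u$ have no zeros in the ball of radius $r_j$ around $\gamma$.
\end{lem}
\begin{proof}
The polynomial $Q=Q_j(\cdot,u)$ is a linear combination of a spanning set of $E_j$ whose coefficients, being monomials in
$u$, are linearly independent over $k$. Hence $|Q(\gamma)|=|e|$. By lemma \ref{l derivatives}(2), $|Q|$ is constant on the
ball of radius $r_j$, so $Q$ has no zero there. The same argument applies to the generic basis vectors.

Conversely, suppose that $Q$ has no zero in the ball of radius $r\leq1$. For $v\in k^N$, the polynomial $Q(\gamma+\tau v)$
has no root with $|\tau|<r$. Factoring it, we get $|\partial_v^iQ(\gamma)|\leq|e|\,r^{-i}$. This inequality persists when
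$u$ is specialized to a point of $\U_j(k)$. By \eqref{e generators}, $|f|\leq|e|^{m_j}r^{-m_j}$, which means that
$r\leq r_j$.
\end{proof}

\begin{pro}\label{p monotone}
We have $r_1\leq r_2\leq\cdots\leq r_d$.
\end{pro}
\begin{proof}
Fix $j<d$, and let $B_i$ be the ball of radius $r_j$ around $\gamma_i$. We claim that for $1\leq i\leq j$,
$$D_{j+1}^i=D_j^i\cup Z_i,\quad\text{with $Z_i$ Zariski closed and disjoint from $B_i$}.$$
For $i=1$, let $Z_1$ be the union of the sets $p_0(Z(h))$, where $h$ runs over the basis vectors of $E_j$ and $F_j$. It is
disjoint from $B_1$ by lemma \ref{l distance} and (P1). Suppose the claim holds for some $i<j$. The set $\Crit(D_j^i)$ is
contained in $\Crit(D_{j+1}^i)$, and the two sets agree outside $Z_i$. So we can take
$$Z_{i+1}=p_i\big(\Crit(D_{j+1}^i)\cap Z_i\big).$$
This set is closed because $p_i$ is finite on $D_{j+1}^i$, and it is disjoint from $B_{i+1}$ by (P2). The claim follows.

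By lemma \ref{l distance}, $D_j^j$ is disjoint from $B_j$. By the claim, so is $D_{j+1}^j$. One more application of (P2)
shows that $D_{j+1}^{j+1}$ is disjoint from $B_{j+1}$. Hence $W_{j+1}(u)$ does not meet the ball of radius $r_j$ around
$\gamma$, and $r_j\leq r_{j+1}$.
\end{proof}

\section{Moving arcs}

In this section and the next we fix a closed point $y\in Y$. We first pass to a cover on which the scales are functions.
We then show that a general arc on this cover can be moved in $d$ independent directions without changing its center.

Choose $e_j\in E_j$ for $0\leq j\leq d$, and $f_j\in F_j$ for $1\leq j\leq d$, generating the principal ideals
$E_j\OO_{Y,y}$ and $F_j\OO_{Y,y}$. Then $e_j^{m_j}/f_j\in\OO_{Y,y}$. Let $L$ be the field obtained from $k(X)$ by adjoining
roots
$$t_j=(e_j^{m_j}/f_j)^{1/m_j},\qquad1\leq j\leq d.$$
It is an abelian Galois extension. Let $Y'$ be the normalization of $Y$ in $L$, let $y'\in Y'$ be a point above $y$, and put
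$A=\OO_{Y',y'}$. The element $t_j\in A$ is a scale at level $j$ of the point of $A^N$ given by the coordinate functions.

From now on the parameter $u$ is a point of $\U_d(k)$. Given $u$, we choose linear coordinates $z_1,\ldots,z_N$ on $V$,
and coordinates on the targets of the $p_i$, such that
$$p_{i-1}\cdots p_0=(z_i,\ldots,z_d),\qquad1\leq i\leq d.$$
We write $\partial_i=\partial/\partial z_i$ and $Q_j=Q_j(\cdot,u)$. Note that $Q_j\in k[z_j,\ldots,z_d]$.

\begin{lem}\label{l choice}
A general $u\in\U_d(k)$ has the following properties.
\begin{itemize}
\item[(1)] The polynomial $Q_j$ generates $e_jA$. Each basis vector of $E_j$ in $u$ generates $e_jA$, and each basis vector
of $F_j$ in $u$ generates $f_jA$ if $j\geq1$. For each basis vector $\omega$ of $F_0$ in $u$, the rational function
$\omega/\omega_0$ is a unit of $A$.
\item[(2)] The elements
$$a_{j,i}:=t_j^i\,\partial_j^iQ_j/Q_j,\qquad i\geq1,$$
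belong to $A$. If $t_j$ is not a unit, then $a_{j,i}$ is a unit for some $i$.
\end{itemize}
\end{lem}
\begin{proof}
The members of a linear system that do not generate its ideal in $A$ form a proper subspace. So do the forms that vanish on
the $d$-plane which is the image of $y$ in $\Gr(d,N)$, and a general $p_0$ is injective on that plane. This gives (1). The
first assertion of (2) follows from lemma \ref{l derivatives}.

Suppose $t_j$ is not a unit. Then no power $Q^m$ in \eqref{e generators} generates $f_jA$, so one of the other polynomials
in \eqref{e generators} does. This is an open condition on the pair $(u,v)$. By \eqref{e power}, there is an $i$ such that
$t_j^i\partial_v^iQ_j/Q_j$ is a unit for general $(u,v)\in\U_j\times V$. This element depends on $v$ only through its image
in $k^{d-j+1}$. For $j=d$ that image is a multiple of the $z_d$-direction. For $j<d$, the $z_j$-direction is $\ker p_j$,
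which is a general line because $p_j$ is not part of the parameter in $\U_j$. In both cases $a_{j,i}$ is a unit for general
$u\in\U_d$.
\end{proof}

Fix such a $u$, general enough for (A2) and (A3) to hold at every step. Let $P_j^i\in k[z_i,\ldots,z_d]$ be a reduced
equation of $D_j^i$, monic in $z_i$ if $i<j$, and with $P_j^j=Q_j$. By a \emph{general arc} we mean a local
$k$-homomorphism $\gamma:A\to k[[s]]$ that kills none of the elements $e_j$, $f_j$, $P_j^i$. We write $h(\gamma)$ for the
image of $h$. Proposition \ref{p monotone} says that
\begin{equation}\label{e divides}
t_j(\gamma)\ \text{ divides }\ t_l(\gamma)\quad\text{whenever }l\leq j.
\end{equation}

Let $R=k[[s,\sigma]]$. We regard an $R$-point of a variety as a family of arcs with parameter $\sigma$. To \emph{ramify} is
to substitute a power of $s$ for $s$. The units of $R[1/s]$ are the elements $s^q\varepsilon$, with $q\in\Z$ and
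$\varepsilon$ a unit of $R$. In particular, a unit $h$ of $R[1/s]$ is the product of $h|_{\sigma=0}$ and a unit of $R$.

\begin{lem}[Abhyankar--Jung]\label{l jung}
After ramifying, the following statements hold.
\begin{itemize}
\item[(1)] A monic polynomial over $R$ whose discriminant is a unit of $R[1/s]$ has all its roots in $R$, and the
differences of distinct roots are units of $R[1/s]$.
\item[(2)] Let $T'\to T$ be a finite morphism of varieties, \'etale over an open set $U\subset T$. Let $\varphi\in T(R)$ map
$\Spec R[1/s]$ into $U$, and let $\gamma\in T'(k[[s]])$ be a lift of $\varphi|_{\sigma=0}$. Then $\varphi$ lifts to a point of
$T'(R)$ that restricts to $\gamma$.
\end{itemize}
\end{lem}
\begin{proof}
By Abhyankar's lemma (\cite{Ab}; \cite{SGA}, XIII, 5.3), every finite \'etale cover of $\Spec R[1/s]$ becomes trivial after
ramifying. In (2), take the section over $\Spec R[1/s]$ that passes through the generic point of $\gamma$. It extends to
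$\Spec R$ because $R$ is normal and $T'\to T$ is finite. In (1), the roots lie in $R$ for the same reason, and their
differences divide the discriminant.
\end{proof}

\begin{pro}\label{p wedge}
Let $\gamma$ be a general arc and let $1\leq j\leq d$. After ramifying, there is a local $k$-homomorphism $\varphi:A\to R$
with $\varphi|_{\sigma=0}=\gamma$ such that
\begin{equation}\label{e wedge}
z_j(\varphi)=z_j(\gamma)+t_j(\gamma)\,\sigma,\qquad z_l(\varphi)=z_l(\gamma)\quad(j<l\leq d),
\end{equation}
and such that all the $e_l(\varphi)$ and $t_l(\varphi)$ are units of $R[1/s]$.
\end{pro}
\begin{proof}
Put $\tau=t_j(\gamma)$. We construct $\varphi$ first in $k^d$, then in $\Xn$, and finally in $Y'$.

\smallskip
\emph{Step 1: a family in $k^d$ that avoids $D_j^1$.} Let $\zeta_j,\ldots,\zeta_d\in R$ be the right-hand sides of
\eqref{e wedge}. Then
$$P_j^j(\zeta_j,\ldots,\zeta_d)=Q_j(\gamma)\Big(1+\sum_{i\geq1}a_{j,i}(\gamma)\frac{\sigma^i}{i!}\Big)$$
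is a unit of $R[1/s]$. By descending induction on $l<j$, we find $\zeta_l\in R$, equal to $z_l(\gamma)$ at $\sigma=0$, such
that $P_j^l(\zeta_l,\ldots,\zeta_d)$ is a unit of $R[1/s]$.

If $P_j^l$ is constant, take $\zeta_l=z_l(\gamma)$. Otherwise, note that the discriminant of $P_j^l$ divides a power of
$P_j^{l+1}$. By lemma \ref{l jung}(1), the polynomial $P_j^l(z_l,\zeta_{l+1},\ldots,\zeta_d)$ has roots
$c_1,\ldots,c_n\in R$ whose differences are units of $R[1/s]$. Put $c_i^0=c_i|_{\sigma=0}$ and $b_i=z_l(\gamma)-c_i^0$. The
$b_i$ are non-zero because $\gamma$ is general. Number the roots so that $b_1$ has the largest order in $s$, and follow this
nearest root:
$$\zeta_l:=c_1+b_1.$$
For $i\neq1$ we have $c_1-c_i\in(c_1^0-c_i^0)(1+\sigma R)$, and $c_1^0-c_i^0=b_i-b_1$ is divisible by $b_i$. Therefore
$\zeta_l-c_i\in b_i(1+\sigma R)$ for all $i$. The product of these elements is a unit of $R[1/s]$, as required.

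\smallskip
\emph{Step 2: the levels below $j$.} By purity of the branch locus (\cite{SGA}, X, 3.1), the finite map $p_0:\Xn\to k^d$ is
\'etale outside $Z(\omega_0)$, hence over the complement of $D_j^1$. By lemma \ref{l jung}(2), $(\zeta_1,\ldots,\zeta_d)$
lifts to a point $\varphi\in\Xn(R)$ that restricts to the image of $\gamma$. The image of $\Spec R[1/s]$ avoids all the sets
$Z(h)$ of step $j$.

Let $l<j$. For each basis vector $h$ of $E_l$, the element $h(\varphi)$ is thus a unit of $R[1/s]$. So it generates the
ideal $h(\gamma)R$, which is $e_l(\gamma)R$ by lemma \ref{l choice}(1). The same applies to $F_l$ if $l\geq1$. Hence
\begin{equation}\label{e constant}
E_l(\varphi)R=e_l(\gamma)R\quad\text{and, if $l\geq1$,}\quad F_l(\varphi)R=f_l(\gamma)R.
\end{equation}
Likewise $(\omega/\omega_0)(\varphi)$ is a unit of $R$ for each basis vector $\omega$ of $F_0$. By linearity,
\begin{equation}\label{e gauss}
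(\omega/\omega_0)(\varphi)\in R\quad\text{for all }\omega\in F_0.
\end{equation}

\smallskip
\emph{Step 3: the family stays close to $\gamma$.} A prime will denote $\partial/\partial\sigma$. We show by descending
induction that $\zeta_l'\in\tau R$ for $1\leq l\leq d$. This is clear for $l\geq j$. Let $l<j$, and put $t=t_l(\gamma)$ and
$e=e_l(\gamma)$. By \eqref{e divides}, $\tau$ divides $t$. If $t_l$ is a unit then so is $\tau$, and there is nothing to
prove. Otherwise choose $i$ such that $a_{l,i}$ is a unit. By \eqref{e constant}, $t$ is a scale of $\varphi$ at level $l$.
Lemma \ref{l derivatives} gives
$$t^{i-1}\,\partial_l^{i-1}Q_l(\varphi)/e\in R.$$
Differentiate with respect to $\sigma$ and multiply by $t$. Since $t$ and $e$ do not depend on $\sigma$, we get
$$\sum_{n=l}^d\frac{t^i\,\partial_n\partial_l^{i-1}Q_l(\varphi)}{e}\ \zeta_n'\ \in\ tR\subset\tau R.$$
The coefficients lie in $R$, again by lemma \ref{l derivatives}. The coefficient of $\zeta_l'$ is a unit, because at
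$\sigma=0$ it is a unit multiple of $a_{l,i}(\gamma)$. Hence $\zeta_l'\in\tau R$.

Where $p_0$ is \'etale, each $dz_n$ with $n>d$ is a linear combination of $dz_1,\ldots,dz_d$ with coefficients of the form
$\omega/\omega_0$. By \eqref{e gauss}, $z_n(\varphi)'\in\tau R$ for these $n$ as well. Integrating, we find that
$z_n(\varphi)\equiv z_n(\gamma)$ modulo $\tau\sigma R$ for all $1\leq n\leq N$.

\smallskip
\emph{Step 4: the remaining levels.} Let $l\geq j$. By \eqref{e divides}, $t_l(\gamma)$ divides $\tau$. Apply lemma
\ref{l derivatives}(2) in the ring $R$, with $\psi=\gamma$ and $\psi'=\varphi$. It shows that \eqref{e constant} holds for
$l$. Thus \eqref{e constant} holds at all levels. The quotients $e_l(\varphi)/e_l(\gamma)$ and $f_l(\varphi)/f_l(\gamma)$ lie
in $R$ and equal $1$ at $\sigma=0$, so they are units.

\smallskip
\emph{Step 5: lifting to $Y'$.} Let $T$ be the closure of the graph of $\Phi$, viewed as a rational map on $\Xn$. Then $Y'$
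is finite over $T$. Let $U\subset\Xn$ be the open set where $p_0$ is \'etale and no $e_l$ or $f_l$ vanishes. The map $\Phi$ is
a morphism on $U$, so $U$ is also an open subset of $T$ and of $Y$. The morphism $Y'\to T$ is \'etale over $U$, since there it
is obtained by extracting roots of units.

We have shown that $\varphi$ maps $\Spec R[1/s]$ into $U$. By \eqref{e constant} and \eqref{e gauss}, $\Phi\circ\varphi$
extends to $\Spec R$, so $\varphi$ is an $R$-point of $T$. By lemma \ref{l jung}(2), it lifts to an $R$-point of $Y'$ that
restricts to $\gamma$. This lift sends the closed point to $y'$, and so defines a local homomorphism $A\to R$. Finally,
$t_l(\varphi)$ is a unit of $R[1/s]$ because $e_l(\varphi)$ and $f_l(\varphi)$ are.
\end{proof}

\section{Toric charts}

We keep the notation of the previous section. To finish the proof of theorem \ref{t main} we show:
\begin{itemize}
\item[(1)] The logarithmic differentials of $A$ have an explicit basis consisting of closed forms.
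\item[(2)] Such a basis makes the completion of $A$ a semigroup ring, on which the Galois group acts diagonally.
\end{itemize}

Let $\Omega^{\log}\subset\Omega_{L/k}$ be the $A$-module generated by the forms $da$ for $a\in A$, and by all the forms
$de_l/e_l$ and $dt_l/t_l$. For $1\leq j\leq d$ we define $\eta_j\in\Omega^{\log}$ as follows. If $t_j$ is a unit, put
$\eta_j=dz_j$. Otherwise, let $i\geq1$ be the smallest index such that $a_{j,i}$ is a unit, and put
$$\eta_j=\begin{cases}dQ_j/Q_j&\text{if }i=1,\\ da_{j,i-1}&\text{if }i>1.\end{cases}$$
In the last case $a_{j,i-1}$ lies in the maximal ideal of $A$.

\begin{pro}\label{p basis}
The forms $\eta_1,\ldots,\eta_d$ are a basis of the $A$-module $\Omega^{\log}$.
\end{pro}
\begin{proof}
Let $\gamma$ be a general arc. Its generic point is a non-singular point of $Y'$. After ramifying, proposition
\ref{p wedge} gives families $\varphi_1,\ldots,\varphi_d$. Their derivatives with respect to $\sigma$ at $\sigma=0$ are
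tangent vectors $v_1,\ldots,v_d$ at that point. Every form in $\Omega^{\log}$ takes values in $k[[s]]$ on them, because
$\varphi_j(A)\subset R$ and because $h'/h\in R$ for every unit $h$ of $R[1/s]$.

We compute $\eta_l(v_j)$ modulo $s$ for $l\geq j$. By \eqref{e wedge}, the vector $v_j$ acts on $k[z_j,\ldots,z_d]$ as
$t_j(\gamma)\partial_j$. If $\eta_l=dz_l$ or $\eta_l=dQ_l/Q_l$, it follows that $\eta_l(v_j)=0$ for $l>j$, and that
$\eta_l(v_l)$ is the unit $t_l(\gamma)$ or $a_{l,1}(\gamma)$. In the remaining case,
$$\eta_l=\frac{t_l^{i-1}}{Q_l}\,d(\partial_l^{i-1}Q_l)+a_{l,i-1}\Big((i-1)\frac{dt_l}{t_l}-\frac{dQ_l}{Q_l}\Big).$$
The second term takes values in $s\,k[[s]]$. The first term vanishes on $v_j$ for $l>j$, and its value on $v_l$ is the unit
$a_{l,i}(\gamma)$. So the matrix $(\eta_l(v_j))$ is triangular modulo $s$ with non-zero diagonal, and it is invertible over
$k[[s]]$.

In particular the $\eta_l$ are a basis of $\Omega_{L/k}$. Write a form of $\Omega^{\log}$ as $\sum c_l\eta_l$ with $c_l\in L$.
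Evaluating on the $v_j$, we see that $c_l(\gamma)\in k[[s]]$ for every general arc at whose generic point all the $c_l$ are
defined. This implies that $c_l\in A$. Indeed, suppose that $c\in L\setminus A$. As $A$ is normal, the closure of the graph
of $c$ in $Y'\times\PP^1$ contains $(y',\infty)$. In that closure there is a curve through $(y',\infty)$ meeting any given
dense open set. A branch of such a curve is a general arc along which $c$ has a pole.
\end{proof}

Let $(B,\m)$ be the completion of $A$, which is a normal domain. Let $G$ be the stabilizer of $y'$ in the Galois group of
$L/k(X)$. It is a finite abelian group, and $\widehat\OO_{Y,y}=B^G$. The next proposition contains part (3) of theorem
\ref{t main}.

\begin{pro}\label{p toric}
There is an isomorphism $B^G\cong k[[\Gamma]]$, where $\Gamma$ is the semigroup of lattice points of a strictly convex
rational polyhedral cone, under which each $e_l$ is a monomial times a unit. If $t_d$ is a unit, we can arrange that
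$\Gamma=\Gamma_1\times\N$, with $z_d-z_d(y)$ corresponding to the generator of $\N$.
\end{pro}
\begin{proof}
Each $\eta_j$ has the form $dg_j$ or $dg_j/g_j$, where $g_j\in A$ is an eigenvector of $G$. Let $J$ be the set of indices of
the second kind. We will use twice the following fact:
\begin{itemize}
\item[$(*)$] A $k$-derivation of $B$ that kills $g_1,\ldots,g_d$ is zero.
\end{itemize}
Indeed, it kills $A$ because $L$ is algebraic over $k(g_1,\ldots,g_d)$, and every derivation of $B$ is continuous.

Let $\xi_1,\ldots,\xi_d$ be the derivations of $L$ dual to $\eta_1,\ldots,\eta_d$. By proposition \ref{p basis}, they preserve
$A$ and the ideals $e_lA$, so they extend to $B$. They commute because the $\eta_j$ are closed. They are eigenvectors of $G$,
and $\xi_j$ is $G$-invariant for $j\in J$. Let $\g$ be their span over $k$, and let
$$\h=\{\xi\in\g\mid\xi(B)\subset\m\}.$$
For $j\notin J$, the coefficient of $\xi_j$ in $\xi\in\g$ is $\xi(g_j)$. Hence $\h$ is contained in the span of the $\xi_j$
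with $j\in J$. It follows that $\h$ commutes with $G$, and that every $g_j$ is an eigenvector of $\h$.

\smallskip
\emph{Step 1: splitting off a non-singular factor.} Choose a set $I$ of $r$ indices such that the $\xi_i$ with $i\in I$ are a
basis of a complement of $\h$ in $\g$. They induce independent linear forms on $\m/\m^2$. Zariski's lemma (\cite{Z1},
Lemma 4) says that if $\xi$ is a derivation of a complete noetherian local $k$-algebra $B$, and $\xi(w)$ is a unit for some
$w\in\m$, then $B=B_1[[w]]$ with $B_1=\ker\xi$. In that situation $\xi$ is a unit times $\partial/\partial w$. So an element
$e$ with $\xi(e)\in eB$ is a unit times $e|_{w=0}\in B_1$.

Apply this to one of the $\xi_i$ with $i\in I$. The others preserve $B_1$, and they induce independent linear forms on its
cotangent space, so we can repeat the argument. We obtain
$$B=C[[w_1,\ldots,w_r]],\qquad C=\bigcap_{i\in I}\ker\xi_i,$$
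and each ideal $e_lB$ is generated by an element of $C$. The complete local ring $(C,\m_C)$ is stable under $G$ and $\h$. We
may replace the $w_i$ by any lifts of a basis of $\m/(\m^2+\m_CB)$, and we choose them to be eigenvectors of $G$. If $t_d$ is a
unit, then $d\notin J$, so $d\in I$. Since $\xi_d(z_d)=1$, we may then take $w_r=z_d-z_d(y)$.

\smallskip
\emph{Step 2: $\h$ acts diagonally.} An element $\xi\in\h$ acts on each finite-dimensional algebra $B/\m^n$. The nilpotent
parts of these actions are derivations and are compatible with one another, so they define a derivation of $B$. It kills every
eigenvector of $\xi$, so it is zero by $(*)$. Thus $\h$ and $G$ are simultaneously diagonalizable on each $B/\m^n$, and on its
subalgebra $C/\m_C^n$. Lifting an eigenbasis of $\m_C/\m_C^2$ through these quotients, we get generators $b_1,\ldots,b_q$ of
$\m_C$ that are eigenvectors of both $\h$ and $G$.

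\smallskip
\emph{Step 3: $C$ is a semigroup ring.} We claim that two non-zero eigenvectors of $\h$ in $C$ with the same weight are
proportional. Their ratio $\rho$ is killed by $\h$ and by the $\xi_i$ with $i\in I$, hence by $\g$. By $(*)$, every
$k$-derivation of $B$ is a linear combination of the $\xi_j$ over $\Frac B$, so it kills $\rho$. Now $B$ is finite over a
power series ring $k[[T_1,\ldots,T_d]]$, and a non-zero multiple of each $\partial/\partial T_i$ extends to a derivation of
$B$. So the minimal polynomial of $\rho$ over $\Frac k[[T_1,\ldots,T_d]]$ has coefficients in $k$. Hence $\rho\in k$, as
claimed.

Let $\Gamma_0\subset\h^*$ be the semigroup generated by the weights of $b_1,\ldots,b_q$. By the claim, no non-empty product of
the $b_i$ has weight zero, and $k[b_1,\ldots,b_q]$ is a $\Gamma_0$-graded domain whose graded pieces have dimension one. As the
group $\Z\Gamma_0$ is free, this algebra is isomorphic to $k[\Gamma_0]$. The induced map $k[[\Gamma_0]]\to C$ is surjective. It
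is also injective: if a series maps to zero, then each of its terms maps to zero in every $C/\m_C^n$, because the terms have
distinct weights. Therefore
$$B=k[[\Gamma_0\times\N^r]],$$
and every monomial is an eigenvector of $G$.

\smallskip
\emph{Step 4: invariants.} It follows that $B^G=k[[\Gamma]]$, where $\Gamma\subset\Gamma_0\times\N^r$ is the semigroup of
invariant monomials. This semigroup is finitely generated and has no non-trivial units. It is saturated because $B^G$ is
normal. If $t_d$ is a unit, then $w_r$ is invariant and $\Gamma=\Gamma_1\times\N$.

Finally, write $e_lB=cB$ with $c\in C$. The ideal $cC=cB\cap C$ is closed and stable under $\h$, so it contains each term of
the series $c\in k[[\Gamma_0]]$. These terms cannot all lie in $c\,\m_C$, so one of them generates $cC$. Thus
$e_l=\varepsilon b$, with $\varepsilon$ a unit of $B$ and $b$ a monomial. As $e_l$ is invariant, $\varepsilon$ is an eigenvector
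of $G$. Its constant term is non-zero, so $\varepsilon$ is invariant, and then so is $b$.
\end{proof}

This completes the proof of theorem \ref{t main}.

\section{Resolution of singularities}

In this section we extend theorem \ref{t main} to projective varieties and deduce resolution of singularities.

Let $X\subset\PP^{N-1}$ be an irreducible projective variety. Let $X^c\subset k^N$ be its affine cone, of dimension $d$, and
let $Y^c\to X^c$ be the Nash--Jung modification with $E_0=k$. The spaces $E_j$ and $F_j$ are stable under scalars, so $k^*$ acts
on $Y^c$. For a linear form $\ell$, let $Y_\ell\subset Y^c$ be the preimage of $\{\ell=1\}$. The action identifies the preimage
of $\{\ell\neq0\}$ with $Y_\ell\times k^*$. Hence the $Y_\ell$ glue to a normal variety $Y$ over $X$, the quotient by $k^*$ of
the part of $Y^c$ lying over $X^c\setminus\{0\}$. We call $Y\to X$ the Nash--Jung modification of the projective variety $X$.

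\begin{teo}\label{t projective}
The morphism $Y\to X$ is projective and is an isomorphism over the non-singular locus of $X$. Every projective automorphism
preserving $X$ lifts to $Y$, and $Y$ has only toric singularities.
\end{teo}
\begin{proof}
The relatively ample line bundle on $Y^c$ given by $\Phi$ is $k^*$-linearized, so it descends to $Y$. The statements on the
non-singular locus and on automorphisms follow from parts (2) and (1) of theorem \ref{t main}.

Let $y\in Y^c$ lie over a point other than the vertex. A wall of step $d$ is a finite union of level sets of the general linear
form $z_d$. So no curve lies in all of these walls, and $E_d$ has finitely many base points. They form a $k^*$-stable set, so
the vertex is the only possible one. Hence $e_d$, $f_d$ and $t_d$ are units at $y$. We may also assume that $z_d(y)\neq0$. Put
$\ell=z_d/z_d(y)$. By proposition \ref{p toric},
$$\widehat\OO_{Y_\ell,y}=\widehat\OO_{Y^c,y}/(z_d-z_d(y))\cong k[[\Gamma_1]].\qedhere$$
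\end{proof}

What is left to do is combinatorial. W\l odarczyk proved, by subdividing cones and in every characteristic, that a variety
which is \'etale locally toric has a projective resolution that is an isomorphism over its non-singular locus (\cite{W}, first
theorem of the introduction).

\begin{cor}[Hironaka]
Every irreducible quasi-projective variety over $k$ has a projective resolution of singularities that is an isomorphism over
the non-singular locus.
\end{cor}
\begin{proof}
Apply theorem \ref{t projective} to a projective closure. By Artin approximation (\cite{Ar}, Corollary 2.6), the resulting
variety is \'etale locally toric, so W\l odarczyk's theorem applies to it.
\end{proof}

For a surface, the theorems say that one Nash--Jung modification leaves only cyclic quotient singularities, that is, the
singularities of normal toric surfaces. In any dimension, they reduce resolution to the toric case without any iteration.

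\begin{thebibliography}{ATW}

\bibitem[Ab]{Ab} S. Abhyankar, \emph{On the ramification of algebraic functions}, Amer. J. Math. 77 (1955).

\bibitem[AdJ]{AdJ} D. Abramovich, A. J. de Jong, \emph{Smoothness, semistability, and toroidal geometry}, J. Algebraic Geom. 6
(1997).

\bibitem[ATW]{ATW} D. Abramovich, M. Temkin, J. W\l odarczyk, \emph{Functorial embedded resolution via weighted blowings up},
Algebra Number Theory 18 (2024).

\bibitem[Ar]{Ar} M. Artin, \emph{Algebraic approximation of structures over complete local rings}, Publ. Math. IH\'ES 36 (1969).

\bibitem[BP]{BP} F. Bogomolov, T. Pantev, \emph{Weak Hironaka theorem}, Math. Res. Lett. 3 (1996).

\bibitem[C1]{C1} F. Castillo, D. Duarte, M. Leyton-\'Alvarez, A. Liendo, \emph{Nash blowup fails to resolve singularities in
dimensions four and higher}, Ann. of Math. (2026).

\bibitem[C2]{C2} F. Castillo, D. Duarte, M. Leyton-\'Alvarez, A. Liendo, \emph{Non-normalized Nash blowup fails to resolve
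singularities in dimension three}, preprint (2025).

\bibitem[D]{D} D. Duarte, \emph{Nash modification on toric surfaces}, RACSAM 108 (2014); arXiv:1110.4346.

\bibitem[GT]{GT} P. D. Gonz\'alez P\'erez, B. Teissier, \emph{Toric geometry and the Semple--Nash modification}, RACSAM 108
(2014); arXiv:0912.0593.

\bibitem[Ha]{Ha} I. Halupczok, \emph{Non-Archimedean Whitney stratifications}, Proc. London Math. Soc. 109 (2014).

\bibitem[Hi]{Hi} H. Hironaka, \emph{Resolution of singularities of an algebraic variety over a field of characteristic zero
I, II}, Ann. of Math. 79 (1964).

\bibitem[J]{J} H. W. E. Jung, \emph{Darstellung der Funktionen eines algebraischen K\"orpers zweier unabh\"angigen
Ver\"anderlichen $x,y$ in der Umgebung einer Stelle $x=a$, $y=b$}, J. Reine Angew. Math. 133 (1908).

\bibitem[Mc]{Mc} M. McQuillan, \emph{Very functorial, very fast, and very easy resolution of singularities}, Geom. Funct. Anal.
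30 (2020).

\bibitem[N]{N} A. Nobile, \emph{Some properties of the Nash blowing-up}, Pacific J. Math. 60 (1975).

\bibitem[PS]{PS} A. Perry, S. Schreieder, \emph{Resolution of singularities in large characteristic}, in: Report on the first
Jane Street Math+AI Workshop, arXiv:2612.50916.

\bibitem[Se]{Se} J. G. Semple, \emph{Some investigations in the geometry of curve and surface elements}, Proc. London Math.
Soc. (3) 4 (1954).

\bibitem[SGA]{SGA} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental (SGA 1)}, Lecture Notes in Math. 224,
Springer, 1971.

\bibitem[Sp]{Sp} M. Spivakovsky, \emph{Sandwiched singularities and desingularization of surfaces by normalized Nash
transformations}, Ann. of Math. 131 (1990).

\bibitem[Te]{Te} B. Teissier, \emph{Vari\'et\'es polaires II. Multiplicit\'es polaires, sections planes, et conditions de
Whitney}, in: Lecture Notes in Math. 961, Springer, 1982.

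\bibitem[TY]{TY} R. Toh-Yama, \emph{Higher Nash blowups of the $A_3$-singularity}, Comm. Algebra 47 (2019).

\bibitem[W]{W} J. W\l odarczyk, \emph{Functorial resolution except for toroidal locus. Toroidal compactification}, Adv. Math. 407
(2022); arXiv:2007.13846.

\bibitem[Y]{Y} T. Yasuda, \emph{Higher Nash blowups}, Compos. Math. 143 (2007).

\bibitem[Z1]{Z1} O. Zariski, \emph{Studies in equisingularity I. Equivalent singularities of plane algebroid curves}, Amer. J.
Math. 87 (1965).

\bibitem[Z2]{Z2} O. Zariski, \emph{Foundations of a general theory of equisingularity on $r$-dimensional algebroid and algebraic
varieties, of embedding dimension $r+1$}, Amer. J. Math. 101 (1979).

\end{thebibliography}

\end{document}
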